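\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Generic scattering above the ground state]{Generic scattering above the ground state for the two dimensional cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For masses up to a threshold strictly above that of the ground state, we show that an open and dense set of $L^2$ data for the focusing cubic Schr\"odinger equation on $\mathbb R^2$ gives global solutions that scatter. In this range soliton resolution therefore holds generically, with no symmetry, weight or regularity, and no blowup dynamics of any kind is stable in $L^2$. The proof uses the spectral property verified in \cite{FMR}.
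\end{abstract}
\maketitle

\section{Introduction}
The focusing cubic Schr\"odinger equation in the plane is
\begin{equation}\label{nls}
iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^2u,\qquad u(0)=u_0\in L^2(\mathbb R^2).
\end{equation}
Its mass, energy and momentum,
\begin{equation}
M(u)=\|u\|_2^2,\qquad E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14\|u\|_4^4,\qquad P(u)=\Im\int\bar u\nabla u,
\end{equation}
are constant in time. With $\la f,g\ra=\Re\int f\bar g$ and $E'(u)=-\Delta u-F(u)$, the equation reads $u_t=-iE'(u)$. It is invariant under the scaling $\lambda^{-1}u(t/\lambda^2,x/\lambda)$ and under the pseudoconformal transform
\begin{equation}\label{pc}
[\mathcal Cu](t,x)=\frac1te^{i|x|^2/4t}u\Big(-\frac1t,\frac xt\Big).
\end{equation}
Both preserve the mass and the $L^4_{t,x}$ norm.

Let $T(u_0)$ be the forward lifespan. A solution \emph{scatters} forward if $T(u_0)=\infty$ and $e^{-it\Delta}u(t)$ converges in $L^2$. This happens exactly when $u\in L^4([0,T(u_0))\times\mathbb R^2)$. We use the standard stability theory, see \cite{TVZ}. Suppose that $\tilde u$ is bounded in $L^\infty_tL^2_x\cap L^4_{t,x}$ and solves \eqref{nls} up to an error of size $\varsigma$ in $L^1_tL^2_x+L^{4/3}_{t,x}$. Suppose also that $u(t_0)-\tilde u(t_0)$ is bounded in $L^2$, with free evolution of size $\varsigma$ in $L^4_{t,x}$. If $\varsigma$ is small, then $u-\tilde u=O(\varsigma)$ in $L^4_{t,x}$, and also in $L^\infty_tL^2_x$ when the data differ by $O(\varsigma)$. In particular, scattering is an open condition in $L^2$.

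The ground state $Q$ is the positive radial solution of $\Delta Q-Q+Q^3=0$. The soliton $e^{it}Q$ does not scatter, and its image under \eqref{pc} blows up. Neither behavior occurs at smaller mass.

\begin{theorem}\label{tD}
If $M(u_0)\le m<M(Q)$, then $u$ is global and $\|u\|_{L^4(\mathbb R\times\mathbb R^2)}\le C(m)$.
\end{theorem}
\begin{proof}
See \cite{D15}.
\end{proof}

The solutions of mass $M(Q)$ were classified in \cite{D23}. Above this mass, the theory rests on the following fact. Write $\Lambda=1+y\cdot\nabla$ and $\eta=\eta_1+i\eta_2$.

\begin{theorem}[Spectral property]\label{tS}
If $\eta\in H^1$, $\eta_1\perp Q,\Lambda Q,yQ$ and $\eta_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$, then
\begin{equation}
H(\eta):=\|\nabla\eta\|_2^2+\int Q(y\cdot\nabla Q)(3\eta_1^2+\eta_2^2)\gtrsim\|\nabla\eta\|_2^2+\int|\eta|^2e^{-|y|}.
\end{equation}
\end{theorem}
\begin{proof}
See \cite{FMR}, where the proof is numerically assisted. The property was formulated in \cite{MR05}.
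\end{proof}

\begin{theorem}\label{tMR}
There is $\alpha_0>0$ with the following property. If $u_0\in H^1$, $\|u_0\|_2<\|Q\|_2+\alpha_0$ and $T=T(u_0)<\infty$, then
\begin{equation}\label{noss}
(T-t)\|\nabla u(t)\|_2^2\to\infty\qquad\text{as }t\nearrow T.
\end{equation}
More precisely, either $\|\nabla u(t)\|_2^2\sim\log|\log(T-t)|/(T-t)$, or $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. The data of the first, log-log, type form an open subset of $H^1$, which contains all negative energy data in this mass range.
\end{theorem}
\begin{proof}
See \cite{MR04,MR05,MR06,R}. Only \eqref{noss} is needed below.
\end{proof}

The log-log regime is also stable in $H^s$ for each $s>0$, see \cite{CR}, and \cite{MMSZ} for higher dimensions. It survives certain random $L^2$ perturbations with high probability \cite{FM}. That paper records its stability in $L^2$ as a long-standing question and suggests a negative answer. The second regime is poorly understood. Examples were built in \cite{BW} and shown to be unstable in \cite{MRS}, but there is no classification. For general $L^2$ solutions, see the sequential result of \cite{Fan} and the bounds on the blowup rate in \cite{KK}.

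According to the soliton resolution conjecture, a generic solution splits into modulated solitons and a free wave. For the equivariant self-dual Chern--Simons--Schr\"odinger equation, which has the same scaling and pseudoconformal symmetries, such a splitting was obtained in \cite{KKO} for data in a weighted Sobolev space. The Liouville theorem of \cite{DL} is a step toward removing the weight. Both papers rely on the nonnegativity of the self-dual energy. Here we treat \eqref{nls}, whose energy has no sign, and we work in $L^2$ itself. We find that for generic data the splitting contains no soliton.

\begin{theorem}[Generic scattering]\label{tmain}
There is $\alpha>0$ such that the data whose solutions are global and scatter in both time directions form an open and dense subset of
\[
\{u_0\in L^2(\mathbb R^2):\|u_0\|_2<\|Q\|_2+\alpha\}.
\]
\end{theorem}

Thus every non-scattering solution in this range, whatever its regularity or blowup rate, has data that are an $L^2$ limit of scattering data in $C_c^\infty$. By \cite{CR}, Theorem \ref{tmain} is false in $H^s$ for every $s>0$.

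\begin{remark}
Like the log-log theory, Theorem \ref{tmain} depends on the numerical verification of Theorem \ref{tS}. It does not describe the solutions in the exceptional nowhere dense set, and it says nothing about large mass.
\end{remark}

We perturb the data by waves of small mass and high frequency, which start far away and arrive while the solution is concentrating. After a preliminary virial estimate, the argument has three steps.

First, we construct a pulse of arbitrarily small mass that removes some mass from a soliton. By Theorem \ref{tD}, what remains disperses.

Second, we show that the core of a concentrated solution, at the moment when this pulse reaches it, has at most the mass of $Q$, up to an error smaller than the mass removed. As in the first step of \cite{DL}, this follows from a virial estimate and the localization of mass.

Third, the pulse must be aimed. Adding it changes the solution, so we use Brouwer's theorem. The obstacle is the second regime of Theorem \ref{tMR}. Near such a solution the core may contract to a very small scale and expand again, so the time of concentration is not a continuous function of the data. We exclude these bounces with a train of much weaker pulses, whose amplitudes are among the unknowns of the fixed point problem. During a deep bounce the train would lower the energy so much that the core could not expand again.

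Several ingredients are borrowed. Lemma \ref{lvir} is a forced version of the refined virial estimate of \cite{MR05}, and the study of $b/\lambda$ comes from \cite{R}. The resonant rectangles of Section 5 appear in \cite{CKSTT}, and their use to create a zero mode in \cite{CDS}. The frequency iteration in that section is in the spirit of the long time Strichartz estimates of \cite{D15}.

\section{A virial estimate for approximate solutions}
This section bounds the time integral of the kinetic energy outside the soliton for solutions of
\begin{equation}\label{forced}
iv_t+\Delta v+F(v)=f,\qquad f\in L^1_tL^2_x .
\end{equation}
Fix $\alpha$ small, and let
\[
\cB=\{v\in H^1:|\|v\|_2-\|Q\|_2|\le2\alpha\},\qquad\cT_a=\{v\in\cB:E(v)\le a\alpha\|\nabla v\|_2^2\}.
\]
By the variational characterization of $Q$ and the implicit function theorem (see \cite{MR05}), each $v\in\cT_2$ has the form
\begin{equation}\label{mod}
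v=\frac\omega\lambda(Q+\eta)\Big(\frac{\cdot-x}\lambda\Big),\qquad|\omega|=1,\qquad\|\eta\|_{H^1}\le\delta,\qquad\eta_1\perp\Lambda Q,\,yQ,\quad\eta_2\perp\Lambda^2Q.
\end{equation}
The parameters are smooth in $v$, and $\delta\to0$ as $\alpha\to0$. On $\cT_1$ put
\[
S=\frac\omega\lambda Q\Big(\frac{\cdot-x}\lambda\Big),\qquad\cQ=\frac1\lambda\Big\la\frac{\cdot-x}\lambda\Big\ra^{-2},
\]
and on $\cB\setminus\cT_1$ put $S=\cQ=0$. Let $w=v-S$. Using a partition of unity, choose a continuous function $D$ on $\cB$ with
\[
\|\nabla w\|_2^2+\|\cQ w\|_2^2\le D(v)\le\|\nabla v\|_2^2,
\]
and with equality on the left on $\cT_{1/2}$.

Likewise, extend $\lambda,x,\omega$ continuously from $\cT_1$ to $\cB$, by gluing them to $\|\nabla Q\|_2/\|\nabla v\|_2$, to the geometric median of $|v|^2dx$, and to $0$. Then $\lambda(v)\sim\|\nabla v\|_2^{-1}$, $|\omega(v)|\le1$, and
\begin{equation}\label{median}
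|x(v)-x_0|\lesssim r\qquad\text{if $B(x_0,r)$ contains $3/4$ of the mass of $v$.}
\end{equation}
Let $\cM$ be the Hardy--Littlewood maximal operator. We have $\cM S\lesssim\cQ$, and $\cQ\lesssim\cM U$ whenever $\|U-v\|_2\le\delta$. Also $\|w\|_4^4\lesssim D$. Since $S$ carries no current, $J=\Im(\bar v\nabla v)$ satisfies $\|J\|_1\lesssim D^{1/2}$. For \eqref{forced} we have $\partial_t|v|^2=-2\operatorname{div}J+2\Im(\bar vf)$, so
\begin{equation}\label{transport}
\Big|\frac d{dt}\int\chi|v|^2\Big|\lesssim\|\nabla\chi\|_\infty D^{1/2}+\Big|\Im\int\chi\bar vf\Big|.
\end{equation}

\begin{theorem}\label{tode}
There are constants $c_0,C_1>0$, depending on $\alpha$, with the following property. Let $v\in C(I;\cB)$ solve \eqref{forced} on a compact interval. Suppose that for a number $A>0$ and a function $\psi\ge0$,
\begin{equation}\label{H}
E(v)_++|P(v)|^2\le c_0D+A,\qquad\int\cQ|f|\,dx\le c_0D+A+\psi,\qquad\int_I\psi\|\nabla v\|_2\,dt\le c_0A^{1/2}.
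\end{equation}
Call an endpoint of $I$ \emph{good} for $I'\subset I$ if its distance to $I'$ is at least $1/A$, or if $\|\nabla v\|_2^2\le A$ there.

\textup{(a)} Suppose that $\|\nabla v(t)\|_2^2\ge C_1A$, that the left endpoint is good for $\{t\}$, and that $0<r\le1/(C_1A)$. Then on $I\cap[t,t+2r]$ we have $\|\nabla v\|_2^2>A$ and $\lambda\lesssim\lambda(t)+A^{1/2}r$. If $t+2r\in I$, then
\[
\int_t^{t+r}D\lesssim Ar+\lambda(t)^2/r.
\]

\textup{(b)} If both endpoints are good for an interval $I'$, then $\int_{I'}D\lesssim1+A|I'|$.
\end{theorem}

\begin{proof}
Write $\phi=\int\cQ|f|\,dx$.

\begin{lemma}\label{lvir}
While $v\in\cT_{1/2}$, there are functions $\mu=\lambda^2(1+O(\delta))$ and $b=O(\delta)$ such that, with absolute constants,
\begin{equation}\label{vir}
|\mu_t+b|\le C\mu(D+\phi),\qquad b_t\ge cD-\frac{b^2}{100\mu}-C\big(E(v)_++|P(v)|^2+\phi\big).
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma]
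Let $ds=\lambda^{-2}dt$, $\omega=e^{i(s+\gamma)}$ and $n=\lambda D^{1/2}$. By Hardy's inequality, $n^2$ is comparable to the right side in Theorem \ref{tS}. Put $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Then
\begin{align*}
\partial_s\eta_1&=L_-\eta_2+\Big(\frac{\lambda_s}\lambda\Lambda+\frac{x_s}\lambda\cdot\nabla\Big)(Q+\eta_1)+\gamma_s\eta_2-R_2+\tilde f_2,\\
\partial_s\eta_2&=-L_+\eta_1+\Big(\frac{\lambda_s}\lambda\Lambda+\frac{x_s}\lambda\cdot\nabla\Big)\eta_2-\gamma_s(Q+\eta_1)+R_1-\tilde f_1,
\end{align*}
where $R=Q(2|\eta|^2+\eta^2)+F(\eta)$ and $\int\la y\ra^{-2}|\tilde f|=\lambda^2\phi$. Recall that $L_+\Lambda Q=-2Q$, $L_-Q=0$, $L_-(yQ)=-2\nabla Q$ and $L_-(|y|^2Q)=-4\Lambda Q$. Differentiating the orthogonality conditions gives
\[
|\lambda_s/\lambda|+|\gamma_s|\lesssim n+\lambda^2\phi,\qquad|x_s/\lambda|\lesssim|\la\eta_2,\nabla Q\ra|+n^2+\lambda^2\phi .
\]
Expanding the momentum and the energy gives
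\begin{equation}\label{EP}
\begin{aligned}
|\la\eta_2,\nabla Q\ra|&\lesssim\lambda|P|+\delta n,\\
2\la\eta_1,Q\ra&=-2\lambda^2E+\|\nabla\eta\|_2^2-\int Q^2(3\eta_1^2+\eta_2^2)+O(\delta n^2).
\end{aligned}
\end{equation}
Let $\varsigma=\lambda^2(|P|^2+\phi)$, and let $\mathrm{Err}$ denote $O(\delta n^2+\delta\lambda^2|E|+n\varsigma^{1/2}+\varsigma)$. For $\beta=\la\eta_2,\Lambda Q\ra$ we obtain
\[
\beta_s=2\la\eta_1,Q\ra+\la R_1,\Lambda Q\ra+\mathrm{Err}=H(\eta)-2\lambda^2E+\mathrm{Err}.
\]

Choose $\Theta$ in the span of $Q$ and $|y|^2Q$ with $\la\Theta,\Lambda Q\ra=1$ and $\Theta\perp\Lambda^2Q$. Put $\tilde\eta=\eta-i\beta\Theta$. The operator acting on $\eta_2$ in $H$ is $\frac12[L_-,\Lambda]$, and $L_-\Theta$ is a multiple of $\Lambda Q$. Hence
\[
H(\eta)=H(\tilde\eta)+\beta\la L_-\eta_2,\Lambda\Theta\ra .
\]
The quantities $p_1=\la\eta_1,\Lambda\Theta\ra$ and $p_2=\la\eta_1,|y|^2Q\ra$ satisfy
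\[
\partial_sp_1=\la L_-\eta_2,\Lambda\Theta\ra+O(n^2+\lambda^2\phi),\qquad\partial_sp_2=-4\beta-\frac{\lambda_s}\lambda\|yQ\|_2^2+O(n^2+\lambda^2\phi).
\]
So $(\beta(1-p_1))_s=H(\tilde\eta)-2\lambda^2E+\mathrm{Err}$. By Theorem \ref{tS} and \eqref{EP}, $H(\tilde\eta)\ge c(n^2-C\beta^2)+\mathrm{Err}$, and $c$ may be decreased without changing $C$. Now take $b=8\beta(1-p_1)/\|yQ\|_2^2$ and $\mu=\lambda^2\exp(2p_2/\|yQ\|_2^2)$.
\end{proof}

We prove (a). If $\|\nabla v\|_2^2\ge4A/\alpha$, then $v\in\cT_{1/2}$ and $|\mu_t|\le1+C\mu(A+\psi)$. For $C_1$ large, a continuity argument shows that this lower bound on the gradient persists at all times of $I$ within $2/(C_1A)$ of $t$. In particular $t-2/(C_1A)\in I$. At these times $q=b/\mu^{1/2}$ satisfies
\[
\mu^{1/2}q_t\ge\tfrac14q^2-C(A+\psi).
\]
The function $\hat q=q+C\int_t\psi\mu^{-1/2}$ differs from $q$ by at most $A^{1/2}$. Where $|\hat q|\ge C'A^{1/2}$, it obeys $\mu^{1/2}\hat q_t\ge\hat q^2/8$. Since $\hat q$ stays finite, on any subinterval $[t_-,t_+]$ we get
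\begin{equation}\label{ric}
q_\pm(t')\lesssim A^{1/2}+\frac{\sup_{[t_-,t_+]}\lambda}{|t'-t_\pm|},
\end{equation}
where $q_\pm$ are the positive and negative parts. Thus $q_-\lesssim A^{1/2}$ on $I\cap[t,t+2r]$.

For $C_2$ large, \eqref{vir} shows that $\nu=\mu^{1/2}e^{-C_2b}$ satisfies $\nu_t\le Cq_-+C\nu(A+\psi)$. This gives the bound on $\lambda$. If $t+2r\in I$, then \eqref{ric} gives $|q|\lesssim A^{1/2}+\lambda(t)/r$ on $[t,t+r]$. Integrating the second inequality in \eqref{vir} finishes (a).

For (b), cut $I'$ into intervals of length at most $r=1/(C_1A)$. On each of them $D\le C_1A$ until the first time $t$ at which $\|\nabla v\|_2^2\ge C_1A$. The right endpoint is good, so (a) forces $t+2r\in I$. Then (a) bounds the rest of the integral by a constant.
\end{proof}

\section{A pulse that disperses the soliton}
We now construct the pulse and compute its effect on a solution close to $Q$. Let $\hat\varphi$ be $ie^{i}$ times a smooth nonnegative function that is positive exactly for $\frac12<|\xi|<1$. Then $e^{it\Delta}\varphi=\mathcal C[e^{is\Delta}a_0]$, with $a_0$ supported in $1\le|y|\le2$.

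Let $\ep$ be small and $|\omega|\le1$. Let $G_-$ solve \eqref{nls} with $G_-(0)=\omega\ep a_0$, and let $Y_\omega$ be the global solution equal to $\mathcal CG_-$ for $t<0$. For $t\ge1$ we have $Y_\omega=\mathcal CG_+$, with $G_+$ a solution on $[-1,0]$. By the local theory in Schwartz space, each of $G_-$, $Y_\omega|_{[-1,1]}$, $G_+$ equals the corresponding piece of $\omega\ep e^{it\Delta}\varphi$, up to $O(\ep^3)$ in $C^\infty_t\cS$.

All the functions $\partial_s^kG_-(0)$ are supported in $1\le|y|\le2$. Fix $\chi\in C_c^\infty(\frac12<|y|<3)$ equal to $1$ near this annulus. By Taylor's formula, $(1-\chi)G_-(s)=O(\ep s^k)$ in $\cS$ for every $k$. Define
\begin{equation}\label{pulse}
Y_\omega^h(t,x)=\frac1hY_\omega\Big(\frac t{h^2},\frac xh\Big),\qquad z^h_\omega=\chi\Big(\frac{hx}t\Big)Y^h_\omega\quad(t\le-h^2),\qquad\rho=\ep^{10}.
\end{equation}

\begin{theorem}\label{tcoll}
Fix $C_0$, and let $\ep$ be sufficiently small. Suppose that
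\[
\|v_0-Q\|_{H^1}\le C_0\ep^{1/2},\qquad M(v_0)\le M(Q)+C_0\rho^2.
\]
Then the solution $W$ of \eqref{nls} with $W(-1)=v_0+z_1^\rho(-1)$ scatters forward.
\end{theorem}

We first record some identities, which follow by direct differentiation. Let $U$ solve \eqref{forced}, let $iz_t+\Delta z+F(z)=e$, and put $v=U-z$. Then $v$ solves \eqref{forced} with forcing $f+f_1$, where
\begin{equation}\label{massid}
f_1=F(v)+F(z)-F(U)-e,\qquad\Im(\bar vf_1)=\Im\big(F(v)\bar z+v^2\bar z^2+v\bar e\big).
\end{equation}
The quantity $\cE=E(U)-E(z)-\la E'(z),v\ra$ satisfies
\begin{equation}\label{Ediff}
|\cE-E(v)|\lesssim\int|v|^3|z|+|v|^2|z|^2
\end{equation}
and
\begin{equation}\label{enid}
\frac d{dt}(\cE-E(U))=-\la F(v)+v^2\bar z,z_t\ra-\int|v|^2\partial_t|z|^2+\la E'(U)-E'(z),ie\ra+\la E'(z),if\ra .
\end{equation}

\begin{proof}[Proof of Theorem \ref{tcoll}]
Take $\omega=1$ and $\Gamma=\ep^{-1/4}$. Let $a$ be $G_+(0)$ times a smooth cutoff that vanishes for $|y|\le\rho\Gamma$ and equals $1$ for $|y|\ge2\rho\Gamma$. For $t\ge1$ put
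\[
z(t,x)=\frac\rho te^{i|x|^2/4t}a\Big(\frac{\rho x}t\Big).
\]
This is the outgoing pulse. It is supported in $|x|\ge\Gamma t$.

\begin{lemma}\label{lcoll}
$W$ exists on $[-1,1]$, and for some $c>0$,
\[
\|W(1)-z(1)-e^{2i}Q\|_{H^1}\lesssim\ep^{1/2},\qquad M(W(1)-z(1))\le M(Q)-c\ep^3\rho .
\]
\end{lemma}
\begin{proof}[Proof of Lemma]
Write $Y=Y_1^\rho$. Changing $v_0$ by $O(\rho^2)$ in $H^1$, we may assume $W(-1)=v_0+Y(-1)$. Let $V$ be the solution with $V(-1)=v_0$, and let $V_0=e^{i(t+1)}Q$. On $[-1,1]$ we have $\|V-V_0\|_{H^1}\lesssim\ep^{1/2}$ and
\begin{equation}\label{Yp}
\|Y(t)\|_p+\rho\|\nabla Y(t)\|_p\lesssim\ep\Big(\frac\rho{|t|+\rho^2}\Big)^{1-2/p},\qquad2\le p\le\infty .
\end{equation}
Placing $V$ in $L^\infty_tL^4_x$ and in $L^\infty_tL^{40}_x$,
\begin{equation}\label{VY}
\|V^2Y\|_{L^1_tL^2_x}+\|VY^2\|_{L^1_tL^2_x}\lesssim\ep\rho^{19/20}=\ep^{1/2}\rho .
\end{equation}
The same bound holds when $\rho\nabla$ falls on $Y$. When it falls on $V$, the bound holds in $L^{4/3}_{t,x}$. By stability and the differentiated equation, $r=W-V-Y$ and $\rho\nabla r$ are $O(\ep^{1/2}\rho)$ in $L^\infty_tL^2_x\cap L^4_{t,x}$. Then \eqref{massid}, with $Y$ in place of $z$, and \eqref{VY} give
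\begin{equation}\label{m1}
M(W(1)-Y(1))=M(v_0)+2\Im\int_{-1}^1\!\int\big(F(V)\bar Y+V^2\bar Y^2\big)+O(\rho^2).
\end{equation}

By \eqref{pc}, $\|Y_1(t)^2\|_{\dot H^{-1/2}}\lesssim\la t\ra^{-1}$. Since $V^2$ is bounded in $H^{1/2}$, the term $V^2\bar Y^2$ contributes $O(\rho^{3/2}|\log\rho|)$. Next split $Y$ into its free part, which has frequency $\sim1/\rho$, and a remainder, which obeys \eqref{Yp} with $\ep^3$ in place of $\ep$. Integrating by parts once in the free part,
\[
\Big|\iint(F(V)-F(V_0))\bar Y\Big|\lesssim(\rho^2+\ep^{7/2}\rho)|\log\rho| .
\]
Moreover $\frac d{dt}\la V_0,Y\ra=-\Im\int F(V_0)\bar Y+\la V_0,iF(Y)\ra$, and $\la V_0,Y\ra=O(\rho^2)$ at $t=-1$.

Since $G_+(0)=O(\ep^3)$ for $|y|\le1$, we have $\|Y(1)-z(1)\|_2\lesssim\ep^3\rho\Gamma$ and $\|Y(1)-z(1)\|_{H^1}\lesssim\rho$. Also $|\la V_0(1),z(1)\ra|\lesssim\rho e^{-\Gamma/2}$. Combining these facts with \eqref{m1},
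\[
M(W(1)-z(1))=M(v_0)+2\int_{-1}^1\la V_0,iF(Y)\ra\,dt+o(\ep^3\rho).
\]
By \eqref{pc}, the spatial Fourier transform of $F(Y_1(t))$ is $O(\ep^3\la t\ra^{-2})$. Rescaling, and using Plancherel and dominated convergence, the last integral is
\[
\ep^3\rho\Big(Q(0)\Re\Big[ie^{-i}\int_{\mathbb R}\int F(e^{it\Delta}\varphi)\,dx\,dt\Big]+o(1)\Big).
\]
The double integral here is a positive multiple of
\[
ie^{i}\iint|\hat\varphi(\xi)\hat\varphi(\xi')\hat\varphi(\xi+\xi')|\,\delta_0(\xi\cdot\xi')\,d\xi\,d\xi' .
\]
This is nonzero, because the annulus contains orthogonal vectors together with their sum. So the bracket is negative.
\end{proof}

For $t\ge1$ let $v=W-z$, and put $\kappa=\ep^3\rho/\Gamma$. The error is $e=(\rho/t)^3e^{i|x|^2/4t}(\Delta a+F(a))(\rho x/t)$. We have
\begin{gather*}
|z|+\rho|\nabla z|+\rho^2|z_t|\lesssim\frac{\ep\rho}t\Big\la\frac{\rho x}t\Big\ra^{-2},\\
\|e\|_2\lesssim\kappa t^{-2},\qquad\|\nabla e\|_2+\|e\|_\infty\lesssim\rho t^{-2}.
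\end{gather*}
Also $z=\operatorname{div}z'+z''$, where $z'=-2it\,x|x|^{-2}z$ and $|z'|+|z''|\lesssim\kappa/t$.

Fix a small absolute constant $m_0$. We bootstrap the bounds
\begin{equation}\label{boot}
M(v)\le M(Q),\qquad E(v)\le1,\qquad\|v(t)\|_{L^2(|x|\ge\Gamma t/16)}\le m_0 .
\end{equation}
Let $\chi_1^2+\chi_2^2=1$, with $\chi_2=0$ for $|x|\le\Gamma t/16$ and $\chi_2=1$ for $|x|\ge\Gamma t/8$. Then
\[
E(v)\ge E(\chi_1v)+\tfrac14\|\chi_2\nabla v\|_2^2-\tfrac12\|\chi_2v^2\|_2^2-C.
\]
The sharp Gagliardo--Nirenberg inequality gives $E(\chi_1v)\ge0$. Sobolev's inequality gives $\|\chi_2v^2\|_2\lesssim\|\nabla(\chi_2v^2)\|_1\lesssim m_0(\|\chi_2\nabla v\|_2+1)$. So on $|x|\ge\Gamma t/8$ we have $\|\nabla v\|_2\lesssim1$ and $\|v\|_4^2\lesssim m_0$.

Integrating by parts, using $z=\operatorname{div}z'+z''$ and $z_t=i(\Delta z+F(z)-e)$,
\begin{equation}\label{early}
\Big|\int F(v)\bar z\Big|\lesssim\frac\kappa t,\qquad\Big|\int F(v)\bar z_t\Big|\lesssim\frac\ep t .
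\end{equation}
The other terms in \eqref{massid} and \eqref{enid} contribute $O(\kappa t^{-2})$ and $O(\ep t^{-2})$, respectively. We use \eqref{early} for $t\le\rho^{-20}$.

For $t\ge\rho^{-20}$ and $l\ge1$, let $X(l)$ be the supremum of the $L^4$ norms of $W$ on $I\times\{|x|\ge\Gamma t/4+l/\rho\}$. Here $I$ ranges over the intervals of length at most $l$ that lie in $[t,2t]$ and in the bootstrap interval. On $|x|\ge\Gamma t/4$ we have $\|W\|_2\lesssim m_0$ and $\|\nabla W\|_2\lesssim\ep/\rho$. Cut $W$ off over a distance $l/(2\rho)$ and apply the Strichartz estimates. This gives
\[
X(1)\lesssim m_0^{1/2},\qquad X(l)\lesssim m_0+X(l/2)^3 .
\]
Hence $X(\rho t)\lesssim1$. So the $L^4$ norm of $v$ on the support of $z$ during $[t,2t]$ is $O(\rho^{-1/4})$, and
\begin{equation}\label{late}
\int_t^{2t}\!\int|v|^3(|z|+|z_t|)\lesssim\rho^{-3}t^{-1/4}.
\end{equation}

By \eqref{early} and \eqref{late}, $M(v)$ changes in total by $O(\kappa|\log\rho|)=o(\ep^3\rho)$, and $E(v)\lesssim\ep^{1/2}$. For real $\theta$ we have $E(e^{is\theta}v)\ge0$ for all $s$. As in \cite{B}, this yields $|\int\nabla\theta\cdot J|\lesssim\|\nabla\theta\|_\infty$. Given $t$, take $\theta=0$ for $|x|\le\Gamma t/32$ and $\theta=1$ for $|x|\ge\Gamma t/16$, and integrate over $[1,t]$. We get $\int\theta|v(t)|^2\lesssim\ep+\Gamma^{-1}$. This closes \eqref{boot}.

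Therefore $M(v(t))\le M(Q)-c\ep^3\rho/2$ throughout. So $v$ is bounded in $H^1$ and $W$ is global. As $t_1\to\infty$, the forward free evolution of $z(t_1)$ tends to zero in $L^4_{t,x}$. Apply Theorem \ref{tD} to the data $v(t_1)$. Stability then shows that $W$ scatters.
\end{proof}

\section{The mass at the time of impact}
This section shows that a correctly aimed pulse disperses any solution that is concentrated enough. Fix $u_0\in H^1$ with $\|Q\|_2\le\|u_0\|_2<\|Q\|_2+\alpha$. Constants may depend on $u_0$ and $\alpha$. Given $\lambda_*>0$, $\sigma\in[0,1]$, $x_*\in\mathbb R^2$ and $|\omega_*|\le1$, put
\begin{equation}\label{aimed}
h=\rho\lambda_*,\qquad\tau(t)=\sigma+\lambda_*^2-t,\qquad z(t,x)=z^h_{\omega_*}(-\tau(t),x-x_*),\qquad0\le t\le\sigma .
\end{equation}

\begin{theorem}\label{timp}
Let $\ep$ be sufficiently small, and then $\lambda_*$ sufficiently small. Let $U\in C([0,\sigma];H^1)$ solve \eqref{forced}. Suppose that each of
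\begin{equation}\label{adm}
\begin{gathered}
\|U(0)-u_0-z(0)\|_{H^1},\qquad\|f\|_{L^1_tL^2_x},\qquad\|U\|_{L^\infty_tH^1_x}\iint|f|\,\cM U,\\
\sup_t\big(E(U(t))-E(U(0))\big),\qquad\sup_t|P(U(t))-P(U(0))|
\end{gathered}
\end{equation}
is at most $\lambda_*^{10}$, and that $v=U-z$ satisfies
\begin{equation}\label{aim}
(\lambda,x,\omega)(v(\sigma))=(\lambda_*,x_*,\omega_*).
\end{equation}
Then every solution with data within $\lambda_*$ of $U(\sigma)$ in $L^2$ scatters forward.
\end{theorem}

\begin{proof}
Both $U$ and $v$ stay in $\cB$. The pulse is supported in
\[
\Omega(t)=\{\tau/(2h)\le|x-x_*|\le3\tau/h\}.
\]
Write $D=D(v)$ and
\[
D'=D+1/\tau,\qquad m=\|v\|_{L^2(\Omega)},\qquad\theta=m+h\tau^{-1/2}\lesssim1 .
\]
In every use of Theorem \ref{tode} we take $\psi=C\int|f|\cM U\,dx$. By \eqref{adm}, the last condition in \eqref{H} will always hold.

\begin{lemma}\label{lin}
On $[0,\sigma]$,
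\begin{equation}\label{enb}
E(v)_++|P(v)|^2+\|f_1\|_2\lesssim1+\frac\ep{\tau(0)}+\ep\theta D'+\ep\int_0^t\frac{\theta D'}\tau\,dt' .
\end{equation}
Moreover, $\int D'\lesssim1$ over any interval on which $\tau$ varies by at most a factor $2$.
\end{lemma}
\begin{proof}[Proof of Lemma]
We first check that the core avoids $\Omega$. Theorem \ref{tode}(b) applies to $U$ with $A=C\ep^2/h^2$. Since $A\tau\ge1$, it gives $\int_t^\sigma D(U)^{1/2}\lesssim\ep\tau/h$. Suppose that $v(t)\in\cT_1$ and $\lambda(t)^2\le\tau$. By \eqref{transport} for $U$, most of the mass of $v(\sigma)$ lies within $C\ep\tau/h$ of $x(t)$. So \eqref{median} gives $|x(t)-x_*|\lesssim\ep\tau/h$. At all other times $\|\nabla v\|_2^2\lesssim D'$. In both cases
\begin{equation}\label{Om}
\|\nabla v\|_{L^2(\Omega)}^2\lesssim D',\qquad\|v\|_{L^4(\Omega)}^2\lesssim mD'^{1/2}.
\end{equation}

Let $\Phi=-|x-x_*|^2/4\tau$. Then $z=\frac{\ep h}\tau e^{i\Phi}a_1$ and $z_t=\frac\ep{h\tau}e^{i\Phi}a_2$. The amplitudes $a_k$ are supported in $\Omega$ and satisfy $|a_k|+\frac\tau h|\nabla a_k|\lesssim1$. Also $|\partial_t|z|^2|\lesssim\ep^2h^2\tau^{-3}$, and $|e|+h^2|\Delta e|\lesssim_k\ep h^{-3}(h^2/\tau)^k$. Since $|\nabla\Phi|\sim1/h$ on $\Omega$, one integration by parts and \eqref{Om} give, for any such amplitude $a$,
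\begin{equation}\label{ibp}
\Big|\int F(v)e^{-i\Phi}a\Big|+\frac h\tau\Big|\int v^2e^{-2i\Phi}a\Big|\lesssim hmD' .
\end{equation}
So the terms of \eqref{enid} not containing $f$ are $O(\ep\theta D'/\tau)$. By \eqref{Ediff} and \eqref{Om},
\begin{equation}\label{f1}
|\cE-E(v)|\lesssim\ep\theta D',\qquad\|f_1\|_2\lesssim\frac{\ep h\theta}\tau D'^{1/2}.
\end{equation}
Thus $f_1$ changes $P(v)$ at the rate $O(\ep h\theta D'/\tau)$. Writing $P(v)=P(U)-P(z)-2\Im\int\bar v\nabla z$, we see that $f$ changes it by $O(1)$ in total, and that $|P(v)|\lesssim1/h$. This proves \eqref{enb}.

Let $A_*=\sup_t\tau(t)\int_0^tD'/\tau\,dt'$, which is finite. On the part of $[0,\sigma]$ where $\tau_0/4\le\tau\le4\tau_0$, condition \eqref{H} holds for $v$ with $A=C(1+\ep A_*)/\tau_0$. Both endpoints are good for the part where $\tau_0\le\tau\le2\tau_0$; at $0$ and $\sigma$ this follows from \eqref{adm} and \eqref{aim}. So $\int D'\lesssim1+\ep A_*$ there. Summing dyadically, $A_*\lesssim1+\ep A_*$, and hence $A_*\lesssim1$.
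\end{proof}

The lemma gives $\int_t^\sigma D^{1/2}\lesssim\tau^{1/2}$. By \eqref{transport} and \eqref{f1}, once $v(\sigma)\in\cT_1$ we have
\begin{equation}\label{conc}
\int_{|x-x_*|\le C\tau^{1/2}}|v(t)|^2\ge\tfrac12M(Q),\qquad0\le t\le\sigma .
\end{equation}
The lemma also gives $\lambda_*^2E(v(\sigma))\lesssim\ep$. So $v(\sigma)$ is indeed in $\cT_1$, and $|\omega_*|=1$. Taking $t=0$ in \eqref{conc} shows that $\tau(0)\gtrsim1$.

Suppose the theorem fails along a sequence $\lambda_{*,n}\to0$, with $\ep$ fixed. Use the symmetries to normalize $(\lambda_*,x_*,\omega_*)=(1,0,1)$. Then $h=\rho$, and the constant terms in \eqref{enb} are $O(\lambda_{*,n}^2)$. Passing to a subsequence, $v_n(\sigma_n)\rightharpoonup v_0$ in $H^1$.

\begin{lemma}\label{lmass}
$M(v_0)\le M(Q)+C\rho^2$.
\end{lemma}
\begin{proof}[Proof of Lemma]
Apply \eqref{transport} on $[t,\sigma_n]$ with a cutoff adapted to $\Omega(t)$. The forcing $f_1$ meets this cutoff only while $\tau\sim\tau(t)$. Hence
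\[
m(t)^2\le\int_{|x|\sim\tau/\rho}|v_n(\sigma_n)|^2+C\rho\tau^{-1/2}+o(1).
\]
By Rellich's theorem we can choose $R_n\to\infty$, with $R_n^4\lambda_{*,n}^2\to0$, so that $\theta\to0$ uniformly for $R_n\le\tau\le R_n^4$. Then
\begin{equation}\label{small}
E(v_n)_++|P(v_n)|^2+\|f_1\|_2\le o(1)\,(D+1/\tau)\qquad\text{for }R_n\le\tau\le R_n^3 .
\end{equation}

We claim that $\tau\|\nabla v_n\|_2^2$ is not uniformly bounded on $2R_n\le\tau\le R_n^2$. If it were, we could rescale $\tau=R_n^2$ to $1$ and take a weak limit. The forcing tends to zero, so the limit $V$ is an $H^1$ solution of \eqref{nls} on $[-1,0)$ with $|t|\|\nabla V(t)\|_2^2\le C$. By \eqref{conc} it blows up at $0$. This contradicts \eqref{noss}.

So along a subsequence there are times $t_n$ in this range, with $\tau_n=\tau(t_n)$, such that $\lambda(t_n)^2/\tau_n\to0$. Let $\delta_n\to0$ slowly. By \eqref{small}, Theorem \ref{tode}(a) applies on $[t_n-\tau_n/\delta_n,t_n+\tau_n/2]$, with $A=\delta_n/\tau_n$ and $r=\tau_n/4$. It gives $t_n'\in[t_n,t_n+r]$ with $\tau_nD(t_n')\to0$. Since $\|w\|_4^4\lesssim D$, for each fixed $R$,
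\[
\int_{|x|\le2R\tau_n^{1/2}}|v_n(t_n')|^2\le M(Q)+o(1).
\]
Now use \eqref{transport} on $[t_n',\sigma_n]$, with a cutoff $\chi$ at radius $R\tau_n^{1/2}$. The flux is $O(1/R)$. Since $|x||\nabla\chi|\lesssim1$, we may absorb $\chi$ into the amplitude in \eqref{ibp}. Then \eqref{massid} gives $|\Im\int\chi\bar vf_1|\lesssim\rho^2D'/\tau$, whose integral is $O(\rho^2)$. Let $n\to\infty$, and then $R\to\infty$.
\end{proof}

The remainder $r_n=v_n(\sigma_n)-v_0$ tends weakly to zero and has $H^1$ norm at most $2\delta$. So $E(r_n)\ge0$, and $E(v_0)\le\liminf E(v_n(\sigma_n))\lesssim\ep$. The function $\eta=v_0-Q$ satisfies the conditions in \eqref{mod}. Expanding the mass and the energy gives
\[
|\la\eta_1,Q\ra|\lesssim E(v_0)_++(M(v_0)-M(Q))_++\|\eta\|_{H^1}^2.
\]
Apply the coercivity of $L_\pm$ from \cite{W,Kw} to $E+M/2$. We obtain $\|\eta\|_{H^1}^2\lesssim\ep$. By Theorem \ref{tcoll}, the solution $W$ with data $v_0+z^\rho_1(-1)$ scatters.

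The small solutions $W_n$ with data $r_n$ are bounded in $L^4_{t,x}\cap L^\infty_tH^1_x$. By compactness and uniqueness they tend to zero in $L^2_{\rm loc}$. Hence $\|WW_n\|_{L^2_{t,x}}\to0$, and $W+W_n$ solves \eqref{nls} up to $o(1)$ in $L^{4/3}_{t,x}$. By stability, all data within $o(1)$ of $U_n(\sigma_n)$ scatter for large $n$. This is a contradiction.
\end{proof}

\section{A train of weak pulses}
In this section we show that waves of vanishing total mass can lower the energy of the low frequency part of a solution. The unit of length here is $\ell$ in the original variables, and $\ell\to0$. Put
\[
K=\ell^{-\kappa_0},\qquad\Xi=K^{-4}\ell^{-3/2},
\]
where $\kappa_0$ is a sufficiently small absolute constant. We write $X\lessapprox Y$ if $X\le K^CY$ for small $\ell$, with $C$ independent of $\kappa_0$. A quantity is \emph{negligible} if it is $O(\ell^k)$ for all $k$. Let $\cP$ be a smooth Fourier cutoff, with values in $[0,1]$, equal to $1$ for $|\xi|\le10K^2$ and to $0$ for $|\xi|\ge20K^2$.

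Fix $L,B\ge1$. For $1\le j\le1/\ell$ let $t_j=j/\ell$, and take $x_j\in\mathbb R^2$ and $a_j\in\mathbb C$ with
\begin{equation}\label{param}
|x_j|\le K\ell^{-2},\qquad\sum_j|a_j|^3\le BK^{-5}\ell^{1/2}.
\end{equation}
By H\"older's inequality, $\sum|a_j|^2\lesssim K^{-10/3}$.

Let $k$ range over $e_1,e_2,e_1+e_2$. Put $\varphi_k(y)=\chi(k\cdot y)\chi(k^\perp\cdot y)$, where $0\le\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. Let $A_{jk}$ solve \eqref{nls} with data $a_{jk}\varphi_k(x/K)$. Here $a_{jk}=-ia_j$ for $k=e_1$, and $a_{jk}=|a_j|$ otherwise. The weak pulses are the Galilean boosts
\begin{equation}\label{train}
Z_{jk}=e^{i\Xi k\cdot(x-x_j)-i\Xi^2|k|^2(t-t_j)}A_{jk}\big(t-t_j,\,x-x_j-2\Xi k(t-t_j)\big),\qquad Z_0=\sum_{j,k}Z_{jk}.
\end{equation}
The small data theory and \eqref{pc} give
\begin{equation}\label{Ajk}
|A_{jk}|\lessapprox|a_j|\la t\ra^{-1},\qquad\big|\nabla|A_{jk}|^2\big|\lessapprox|a_j|^2\la t\ra^{-3}.
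\end{equation}
Moreover $A_{jk}$ is negligible for $|x|\ge K^2\la t\ra$, and $\hat A_{jk}$ is negligible for $|\xi|\ge1$. Since $\Xi/\ell\gg K^2\ell^{-2}$, pulses with different $j$ have disjoint supports on $[0,\ell^{-2}]$, up to negligible errors. So on that interval
\begin{equation}\label{Z0}
\|Z_0\|_{L^\infty_tL^2_x}^2\lesssim K^{-4/3},\qquad\|Z_0\|_{L^4_{t,x}}\lessapprox\ell^{1/6},\qquad\|Z_0\|_{L^2_tL^\infty_x}\lessapprox1 .
\end{equation}

\begin{theorem}\label{ttrain}
Let $g$ range over a set that is bounded in every $H^s$, with $|\|g\|_2-\|Q\|_2|\le\frac32\alpha$. Let $u$ solve \eqref{nls} on $[0,T_0]$, $T_0\le\ell^{-2}$, with $u(0)=\ell g(\ell\,\cdot)+Z_0(0)$. Put $U=\cP u$ and $f=F(U)-\cP F(u)$. Assume that
\begin{equation}\label{apriori}
\|\nabla U\|_{L^\infty_tL^2_x}\le1,\qquad\int_0^{T_0}D(U)\le L,\qquad\|f\|_{L^1_tL^2_x}\le\ell^{1/2}.
\end{equation}
Assume also that whenever $a_j\ne0$,
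\begin{equation}\label{gate}
t_j+\frac1\ell\le T_0,\qquad U(t_j)\in\cT_{1/2},\qquad\lambda(U(t_j))\le2L,\qquad\int_{|t-t_j|\le1/\ell}D(U)\le2L\ell,
\end{equation}
and that in this case $x_j=x(U(t_j))$ and $a_j=|a_j|\,\omega(U(t_j))$. Then, uniformly as $\ell\to0$,
\begin{gather}
\|f\|_{L^1_tL^2_x}\lessapprox\ell^{3/4},\qquad\iint|f|\,\cM U+\sup_t|P(U(t))-P(U(0))|\lessapprox\ell^{3/2},\label{c1}\\
\|u-U\|_{L^\infty_tL^2_x}=o(1),\qquad\sup_tE(U(t))\le E(U(0))+o(\ell^2),\label{c2}\\
E(U(T_0))\le E(U(0))-\frac cLK^5\ell^{3/2}\sum_j|a_j|^3+o(\ell^2).\label{c3}
\end{gather}
\end{theorem}

\begin{proof}
The symbols $S,w,\cQ,D,J$ refer to $U$, which solves \eqref{forced}. Let $Z=u-U$. By \eqref{apriori} and \eqref{Z0}, $\|U(t)\|_2=\|g\|_2+o(1)$. Thus $U\in\cB$, and $\|Z(t)\|_2^2\le M(u)-M(U)=o(1)$. We write $L^p$ for $L^p_{t,x}$.

We begin with two smoothing estimates. Suppose that $U(t),U(t')\in\cT_1$. Then $\lambda\gtrsim1$, and \eqref{transport} gives
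\begin{equation}\label{lip}
|x(t)-x(t')|+\lambda(t')\lesssim\lambda(t)+|t-t'| .
\end{equation}
Let $K\le N\le\Xi$ and $d=N|t-t'|$, and let $P_N$ be a smooth cutoff to $|\xi|\ge N/2$. We claim that
\[
\|\cQ(t)e^{i(t-t')\Delta}P_N\cQ(t')\|_{L^2_x\to L^2_x}\lesssim\la d\ra^{-1}.
\]
If $d\lesssim\lambda(t)+\lambda(t')$, this follows from $\cQ\le1/\lambda$. Otherwise, each weight is $O(1/d)$ outside the ball of radius $d/100$ about its center. Between these balls the kernel is $O(N^2(Nd)^{-10})$, by \eqref{lip} and nonstationary phase. This proves the claim. By the $TT^*$ argument,
\begin{equation}\label{sm1}
\|\cQ e^{it\Delta}G\|_{L^2}\lesssim(|\log\ell|/N)^{1/2}\|G\|_2\qquad\text{if }\operatorname{supp}\hat G\subset\{|\xi|\ge N\}.
\end{equation}

Next, by the mass identity and Bernstein's inequality,
\[
\int\sup_{t,x_2}|U|^2dx_1\le\big\|\partial_2|U(0)|^2\big\|_1+\int\big\|\partial_2\partial_t|U|^2\big\|_1dt\lessapprox1+\int(D^{1/2}+\|f\|_2)\,dt\lessapprox\ell^{-1},
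\]
and similarly with the coordinates exchanged. The one dimensional smoothing estimate of \cite{KPV} bounds $e^{it\Delta}G$ in $L^\infty_{x_1}L^2_{t,x_2}$ by $C\||\xi_1|^{-1/2}\hat G\|_2$. Therefore
\begin{equation}\label{sm2}
\|Ue^{it\Delta}G\|_{L^2}\lessapprox\ell^{1/4}\|G\|_2\qquad\text{if }\operatorname{supp}\hat G\subset\{|\xi|\ge\Xi/2\}.
\end{equation}

We combine \eqref{sm1}, \eqref{sm2} and the Strichartz estimates with their duals, inserting any bounded multiplier with the stated support. The retarded estimates follow from \cite{CK} when the time exponents differ. When both equal $2$, they follow with a loss of $|\log\ell|$, by a Whitney decomposition of $\{t'<t\}$ down to scale $\ell^{10}$.

\begin{lemma}\label{lgap}
Let $\Pi_r$ be the projection to $\{\operatorname{dist}(\xi,\Xi\mathbb Z^2)\ge r\}$. Then $\Pi_{K^2}u$ is negligible in $L^\infty_tL^2_x\cap L^4$.
\end{lemma}
\begin{proof}[Proof of Lemma]
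Fix $\varsigma$ small. Divide $[0,T_0]$ into $O_{L,\varsigma}(1)$ intervals $I$ with $\|w\|_{L^4(I)}\le\varsigma$. On each, let $\|G\|_X=\|G\|_{L^\infty_tL^2_x}+\|G\|_{L^4}+\|\cQ G\|_{L^2}$. Let $\Pi$ be $1-\cP$, or $\Pi_r$ with $r\ge K$. Then $\Pi u=o(1)$ in $L^\infty_tL^2_x$, and $\Pi F(S)$ is negligible. Also
\[
|F(u)-F(S)|\lesssim\cQ^2(|w|+|Z|)+(|w|+|Z|)^3 .
\]
Hence $\|\Pi u\|_X\lesssim o(1)(1+\|Z\|_X)+(\varsigma+\|Z\|_X)^3$. Taking $\Pi=1-\cP$ and using continuity, we get $\|Z\|_X\le\varsigma$. Then $\|\Pi_ru\|_X\le\varsigma$ for all $r\ge K$.

Since $\Pi_{3r}F(u-\Pi_ru)=0$, the same estimates give
\[
\|\Pi_{3r}u\|_X\le C\|\Pi_{3r}u(\min I)\|_2+C\varsigma^2\|\Pi_ru\|_X .
\]
Given $p$, choose $C\varsigma^2\le3^{-p-1}$. The data satisfy $\|\Pi_ru(0)\|_2\lesssim_p(K/r)^p$. Iterating in $r$, and then over the intervals, we obtain $\|\Pi_ru\|_X\lesssim_p(K/r)^p$.
\end{proof}

From now on negligible errors are omitted. Thus $U$ has frequencies $|\xi|\le K^2$, and $Z$ has frequencies within $K^2$ of the nonzero lattice points.

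For each $j$ with $a_j\ne0$, cover $[0,T_0]$ by intervals $I$ of length $\sim1$, one of them centered at $t_j$. Let $s_I=1+\operatorname{dist}(I,t_j)$. During $I$, the pulse $Z_{jk}$ stays in a strip $\Sigma_I$ of width $\lessapprox s_I$, and it passes any given point in time $\lessapprox s_I/\Xi$. By \eqref{Ajk},
\begin{equation}\label{trans}
\sup_x\int_I\Big(|Z_{jk}|^2+s_I\big|\nabla|Z_{jk}|^2\big|\Big)dt\lessapprox\ell^{3/2}|a_j|^2s_I^{-1}.
\end{equation}
Since $\|U_t\|_2\lessapprox1+\|f\|_2$, we have $\|\sup_I|U|\|_2\lessapprox1$. Put $U^*=\cM\cM U$, which dominates both $|U|$ and $\cQ$. Then
\begin{equation}\label{UZ}
\|U^*Z_0\|_{L^2}\lessapprox\ell^{3/4}.
\end{equation}

\begin{lemma}\label{lzeta}
The difference $\zeta=Z-Z_0$ satisfies
\[
N(\zeta):=\|\zeta\|_{L^4}+\ell^{-1/4}\|U\zeta\|_{L^2}+\ell^{-3/4}\|\cQ\zeta\|_{L^2}\lessapprox\ell^{11/12}.
\]
\end{lemma}
\begin{proof}[Proof of Lemma]
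We have $\zeta(0)=0$. The source in the equation for $\zeta$ is the part of $F(u)-F(U)-\sum F(Z_{jk})$ at frequencies $|\xi|\ge\Xi/2$. The three pulses with a given $j$ overlap for a time $\lessapprox\ell^{3/2}$. So $F(Z_0)-\sum F(Z_{jk})$ has size $\lessapprox\ell^2$ in $L^1_tL^2_x$. The other terms are $O(|U|^2|Z|+|U||Z|^2+(|Z_0|+|\zeta|)^2|\zeta|)$. Thus
\[
N(\zeta)\lessapprox\ell^2+(\ell^{1/4}+\|Z\|_{L^4})\|UZ\|_{L^2}+(\ell^{1/6}+N(\zeta))^2N(\zeta).
\]
Here $\|Z\|_{L^4}\lessapprox\ell^{1/6}+N(\zeta)$ and $\|UZ\|_{L^2}\lessapprox\ell^{3/4}+\ell^{1/4}N(\zeta)$. A continuity argument finishes the proof.
\end{proof}

Keeping the products whose frequencies lie near the origin, we find
\begin{equation}\label{fdec}
-f=2VU+2\sum_jZ_{j,e_1}Z_{j,e_2}\bar Z_{j,e_1+e_2}+\cP\cR,\qquad V=\sum_{j,k}|Z_{jk}|^2 .
\end{equation}
Here $|\cR|\lesssim(|Z_0|+|\zeta|)\cR_1$, where $\cR_1=(|U|+|Z_0|+|\zeta|)|\zeta|$ satisfies $\|\cR_1\|_{L^2}\lessapprox\ell^{13/12}$.

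The middle term of \eqref{fdec} has size $\lessapprox\ell^2$ in $L^1_tL^2_x$. For the first term, \eqref{Z0} and \eqref{UZ} give
\[
\|VU\|_{L^1_tL^2_x}\lessapprox\ell^{3/4},\qquad\iint V|U|U^*\lessapprox\ell^{3/2}.
\]
For the last term, $\|\cR\|_{L^{4/3}}\lessapprox\ell^{1/3}\|\zeta\|_{L^4}\lessapprox\ell^{5/4}$. By Bernstein's inequality and $T_0\le\ell^{-2}$, this gives $\|\cP\cR\|_{L^1_tL^2_x}\lessapprox\ell^{3/4}$. Also $\|U^*\|_{L^4}\lesssim\ell^{-1/2}$, so
\[
\iint|\cP\cR|\,\cM U\lesssim\iint|\cR|U^*\lessapprox(\ell^{3/4}+\ell^{5/12})\ell^{13/12}\lessapprox\ell^{3/2}.
\]
Since $|\nabla U|\lessapprox\cM U$, the bound on the momentum follows as well. This proves \eqref{c1}.

It remains to integrate $\frac d{dt}E(U)=\la E'(U),-if\ra$. Fix $j$ with $a_j\ne0$, and put
\[
\Omega_I=\{|x-x_j|\ge K^{1/2}s_I\},\qquad d_I=\Big(\int_ID\Big)^{1/2}+\ell^{3/4}.
\]
The pulses $Z_{jk}$ leave the regions $I\times\Omega_I$ only in the \emph{collision zone}, where $|x-x_j|\le K^{1/2}$ and $|t-t_j|\lessapprox\ell^{3/2}$. By \eqref{lip}, $S$ is negligible on $I\times\Omega_I$. So $\nabla U$, $E'(U)$ and their time derivatives have size $\lessapprox D^{1/2}+\|f\|_2$ in $L^2(\Omega_I)$. By the trace inequality, $\|w\|_{L^2(\Sigma_I)}^2\lessapprox s_ID^{1/2}$. The fundamental theorem of calculus in $t$ now gives
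\begin{equation}\label{ext}
\big\|\sup_I(|\nabla U|+|E'(U)|)\big\|_{L^2(\Omega_I)}\lessapprox d_I,\qquad\big\|\sup_I|U|\big\|_{L^2(\Omega_I\cap\Sigma_I)}\lessapprox(s_Id_I)^{1/4}.
\end{equation}
Use \eqref{gate} for $s_I\le1/(2\ell)$, and \eqref{apriori} for the other intervals. We get
\begin{equation}\label{sums}
\sum_Is_I^{-1}d_I^2\lessapprox\ell,\qquad\sum_Is_I^{-7/4}d_I^{5/4}\lessapprox\ell^{5/8}.
\end{equation}
Finally, for $|t-t_j|\le1$,
\begin{equation}\label{freeze}
\|U(t)-U(t_j)\|_{H^2}\lessapprox|t-t_j|+\ell^{3/4}.
\end{equation}
Averaging $\|J\|_1\lesssim D^{1/2}$ over $|t-t_j|\le\ell^{1/3}$, we deduce that $\|J(t_j)\|_1\lessapprox\ell^{1/3}$. We now treat the three terms of \eqref{fdec}.

\medskip\noindent\emph{The remainder.} We have $|\cR|\lesssim(|U|+|\zeta|)|\zeta|^2+|Z_0|\cR_1$. Since $|E'(U)|\lessapprox\cQ+\cM w$, Lemma \ref{lzeta} gives $\|E'(U)\zeta\|_{L^2}\lessapprox\ell^{11/12}$. So the first part contributes $\lessapprox\ell^{11/12}\ell^{7/6}=\ell^{25/12}$.

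Outside the collision zones, \eqref{trans}, \eqref{ext} and \eqref{sums} give $\|E'(U)Z_0\|_{L^2}\lessapprox\ell^{5/4}$. There the second part contributes $\lessapprox\ell^{7/3}$. Inside the collision zones $U\in\cT_1$ by \eqref{freeze}, so $1\lessapprox\cQ$. The contribution there is $\lessapprox(\|\cQ Z_0\|_{L^2}+\|\cQ\zeta\|_{L^2})\|\cQ\zeta\|_{L^2}\lessapprox\ell^{29/12}$. All of these are $o(\ell^2)$.

\medskip\noindent\emph{The potential.} Here $\la E'(U),2iVU\ra=2\int\nabla V\cdot J$. By \eqref{trans}, \eqref{ext} and \eqref{sums}, the regions $I\times\Omega_I$ contribute $\lessapprox\ell^{3/2+5/8}$.

In the collision zones, replace $J$ by $J(t_j)$ and $A_{jk}$ by its initial value. The total error is $\lessapprox\ell^{9/4}$. Since $\chi=1$ near $0$, the function $|Z_{jk}|^2$ then depends only on $k\cdot x-2\Xi|k|^2t$ in the zone. So the time integral of its gradient over a complete collision is zero. At any time at most one collision is incomplete, and it contributes $\lessapprox\ell^{3/2}|a_j|^2\|J(t_j)\|_1\lessapprox\ell^{13/6}$. Again all of these are $o(\ell^2)$.

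\medskip\noindent\emph{The resonant term.} The oscillating factors cancel, because $|e_1|^2+|e_2|^2=|e_1+e_2|^2$. Freeze $U$ and the $A_{jk}$ as before. Up to time $t$, the $j$-th term contributes
\[
\frac{2K}\Xi|a_j|^3\Big(\Big\la E'(U(t_j)),\,\omega_j\Phi_t\Big(\frac{\cdot-x_j}K\Big)\Big\ra+o(1)\Big),\qquad\Phi_t(y)=\int_{-\infty}^{\Xi(t-t_j)/K}\prod_k\varphi_k(y-2sk)\,ds,
\]
where $\omega_j=\omega(U(t_j))$. The functions $\Phi_t\ge0$ are bounded in $C_c^\infty$. After the collision, $\Phi_t(0)$ is a fixed positive number.

The term $\Delta U$ contributes $O(1/K)$ to the pairing. By \eqref{ext}, the $L^3_x$ norm of $U(t_j)$ on $|x-x_j|\ge K^{1/2}$ is $o(1)$. So the pairing equals
\[
-\Phi_t(0)\Re\Big(\bar\omega_j\int F(U(t_j))\Big)+o(1)=-\frac{\Phi_t(0)}{\lambda(t_j)}\Big(\int Q^3+O(\delta)\Big)+o(1).
\]
Since $\frac K\Xi\sum|a_j|^3\le B\ell^2$ and $\lambda(t_j)\le2L$, we obtain \eqref{c2} and \eqref{c3}.
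\end{proof}

\section{Generic scattering}
We can now aim the pulse of Section 3, using the train to prevent bounces.

\begin{proof}[Proof of Theorem \ref{tmain}]
Forward and backward scattering are open conditions. By time reversal, it is enough to prove that forward scattering is dense. Suppose that an open ball in the given mass range contains no forward scattering data. Let $\mathcal O$ be its image under multiplication by $e^{-i|x|^2/4}$. By the pseudoconformal symmetry, every solution with data in $\mathcal O$ blows up by time $1$. Fix a Schwartz function $u_0\in\mathcal O$. By Theorem \ref{tD}, $\|u_0\|_2\ge\|Q\|_2$.

Choose $\ep$, and then $\lambda_*$, as in Theorem \ref{timp}. We also require that $\ep$ be small compared with $\alpha$ and with $\operatorname{dist}(u_0,\partial\mathcal O)$, and that $\lambda_*<\lambda(u_0)/2$. Then choose $A\ll L\ll B$ large, in this order, and finally $\ell$ small. We rescale $Z_0$, $\cP$, $t_j$ and $x_j$ from Section 5 to the original variables, so that $t_j=j\ell$.

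The parameters
\[
p=\big(\sigma,x_*,\omega_*,(a_j,x_j)_j\big)
\]
range over the compact convex set given by $0\le\sigma\le1$, $|x_*|\le K/\ell$, $|\omega_*|\le1$ and \eqref{param}. Let $z$ be the pulse \eqref{aimed}, and let $u$ be the solution with
\[
u(0)=u_0+z(0)+Z_0(0)\in\mathcal O .
\]
Put $U=\cP u$, $f=F(U)-\cP F(u)$ and $v=U-z$. Consider the strictly increasing function
\begin{equation}\label{clock}
R(t)=\ell\max_{[0,t]}\|\nabla U\|_2+\frac1L\int_0^t(1+D(U))\,dt'+\ell^{-1/2}\int_0^t\|f\|_2\,dt' .
\end{equation}
We have $R(0)<1$. While $R\le1$, the function $U$ stays in the interior of $\cB$ and is bounded in $H^1$, and $\|u-U\|_2=o(1)$. Conservation of energy then bounds $u$ in $H^1$. So $R(\sigma_0)=1$ for a unique $\sigma_0<T(u(0))\le1$. This time depends continuously on $p$. Let $\sigma'=\min(\sigma,\sigma_0)$.

Choose continuous functions $g_j(p)\in[0,1]$ that vanish unless \eqref{gate} holds on $[0,\sigma']$, and that equal $1$ when
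\begin{equation}\label{open}
t_j+2\ell\le\sigma',\qquad U(t_j)\in\cT_{1/4},\qquad\lambda(U(t_j))\le L\ell,\qquad\int_{|t-t_j|\le\ell}D(U)\le L\ell .
\end{equation}
With $U_j=U(\min(t_j,\sigma'))$, define a map of the parameter set by
\begin{gather*}
\sigma\mapsto\sigma+\lambda(v(\sigma'))-\lambda_*,\qquad x_*\mapsto x(v(\sigma')),\qquad\omega_*\mapsto\omega(v(\sigma')),\\
x_j\mapsto x(U_j),\qquad a_j\mapsto\Big(\frac{BK^{-5}\ell^{1/2}g_j}{\max(1,\sum_ig_i)}\Big)^{1/3}\omega(U_j).
\end{gather*}
The new values of $\sigma$, $x_*$, $x_j$ are projected to their allowed ranges. By \eqref{transport} and \eqref{median}, the new centers are $O(1/\ell)$, so they are not moved by this projection. The map is continuous. By Brouwer's theorem it has a fixed point, which we consider from now on.

If $\sigma=0$, then $\lambda(v(0))>\lambda_*$ and $\sigma$ is not fixed. So $\sigma>0$. It follows that $\lambda(v(\sigma'))\ge\lambda_*$, with equality unless $\sigma=1$. For $A$ large, depending only on $u_0$, $\ep$ and $\lambda_*$, we therefore have
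\begin{equation}\label{ends}
\|\nabla U(t)\|_2^2+|E(U(t))|+|P(U(t))|^2\le A/4\qquad\text{for }t=0,\ \sigma' .
\end{equation}
Theorem \ref{ttrain} applies on $[0,\sigma']$. In the original variables, \eqref{c1} and \eqref{c2} show that all the quantities in \eqref{adm} are $o(1)$ as $\ell\to0$. In particular $U$ satisfies \eqref{H}, and both endpoints are good. By Theorem \ref{tode}(b) and \eqref{c1}, the last two terms in \eqref{clock} have sum at most $1/2$ at $t=\sigma'$.

We claim that $R(\sigma')<1$. If not, then $\|\nabla U(t_*)\|_2\ge1/(2\ell)$ for some $t_*\le\sigma'$. By Theorem \ref{tode}(a) and \eqref{ends}, $t_*+6\ell\le\sigma'$. The same theorem with $r=3\ell$ gives
\[
\lambda(U(t))\lesssim A^{1/2}\ell\quad\text{on }[t_*,t_*+3\ell],\qquad\int_{t_*}^{t_*+3\ell}D(U)\lesssim A\ell .
\]
Some $t_j$ lies in $[t_*+\ell,t_*+2\ell]$, and it satisfies \eqref{open}. So $g_j=1$, and hence $\sum|a_i|^3=BK^{-5}\ell^{1/2}$. Now \eqref{c3} gives
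\[
E(U(\sigma'))\le A-cB/L .
\]
For $B$ large this contradicts \eqref{ends}, and the claim is proved.

Thus $\sigma'=\sigma<\sigma_0<1$, and \eqref{aim} holds. For small $\ell$, all the hypotheses of Theorem \ref{timp} are satisfied, and $\|u(\sigma)-U(\sigma)\|_2\le\lambda_*$. Hence $u$ scatters forward. This contradicts $u(0)\in\mathcal O$.
\end{proof}

\end{document}
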